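\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{The diagonal property for Fano varieties of Picard number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbf{Z}}
\def\C{\mathbf{C}}
\def\P{\mathbf{P}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\maketitle

A smooth complex projective variety $X$ of dimension $n$ has the
\emph{diagonal property} if the diagonal in $X\times X$ is the zero
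scheme of a section of a vector bundle of rank $n$. The basic example
is a Grassmannian, with its tautological subbundle $S$ and quotient
bundle $Q$: the natural map $S_x\to Q_y$ vanishes exactly when $x=y$.
The resulting Koszul resolution of the diagonal underlies the
description of the derived category of a Grassmannian
\cite{Beilinson, KapranovGr}, and one would like to know which other
varieties have such a resolution.

We solve this problem for Fano varieties of Picard number 1, in all
dimensions. Such a variety has the diagonal property if and only if it
is a Grassmannian, and then the bundle and its section are the
tautological ones (Theorem \ref{main}). Projective spaces count as
Grassmannians. The same classification follows for every smooth
projective variety whose Picard group is generated by an effective
ample divisor (Corollary \ref{picard}). For example, projective space
and the quadric fourfold are the only smooth complete intersections of
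dimension at least 3 with the diagonal property.

Fulton and Pragacz asked in 1996 whether the diagonal property, which
holds for the flag varieties of $SL(n)$, also holds for those of the
other classical groups. Pragacz, Srinivas, and Pati took up the problem
for arbitrary varieties \cite{PSP}. When the Picard group is generated
by an effective ample divisor, they proved that a variety with the
diagonal property is Fano of index at least 2, and that in dimension 2
it is $\P^2$ \cite[Theorems 1 and 2]{PSP}. They also excluded the
quadrics of odd dimension at least 3, but left the cubic threefold
undecided. Kaji--Pragacz and Kaji excluded many more homogeneous
varieties by topological methods \cite{KP, Kaji}. Theorem \ref{main}
makes no homogeneity assumption, and in particular it answers the
question of Fulton and Pragacz for all homogeneous varieties of Picard
number 1.

The main step is to show that the diagonal property makes the shifted
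tangent bundle $T[-1]$ into an associative algebra in the derived
category of $X$. The commutator is the Lie bracket which Kapranov
defined using the Atiyah class \cite{KapranovRW}. Associativity forces
Virasoro constraints on the characteristic numbers of $X$, of the kind
that Lim and Moreira studied for Grassmannians \cite{LM}. Together with
the Hodge--Riemann relations, these constraints determine the bundle on
a product of two minimal rational curves, and from there we reconstruct
$X$.

The Fano assumption is needed, since every abelian surface has the
diagonal property \cite[Theorem 1]{PSP}. We do not know whether Theorem
\ref{main} holds in positive characteristic. For higher Picard number
there are more examples, including all rational surfaces. Is every
rationally connected variety with the diagonal property rational?

\section{Minimal rational curves}
\label{curves}

We work over $\C$, and Fano varieties are smooth. Let $X$ be a Fano
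variety of dimension $n$ and Picard number 1, with tangent bundle $T$.
Then $X$ is rationally connected and simply connected, and
$H^i(X,O)=0$ for $i>0$. Write $O(1)$ for the ample generator of
$\Pic(X)=H^2(X,\Z)$, and $h$ for its class. Degrees of curves are taken
with respect to $h$. The degree of a sheaf $F$ on $X$ is defined by
$c_1(F)=(\deg F)h$, and the index of $X$ is $\iota=\deg T$.

We use the following standard facts \cite[sections II.2, II.3, and
IV.2]{Kollar}, \cite[section 1]{Hwang}. A nonconstant map
$f\colon\P^1\to X$ is \emph{free} if $H^1(\P^1,f^*T(-1))=0$. Let $d$ be
the smallest degree of a free map. In each irreducible component of the
space of free maps of degree $d$, a general map satisfies
\begin{equation}
\label{standard}
f^*T\cong O(2)\oplus O(1)^{e}\oplus O^{n-1-e},\qquad e=\iota d-2.
\end{equation}
Fix a component, and let $H$ be the open subset where \eqref{standard}
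holds. It is a smooth irreducible variety, invariant under
reparametrization. The morphism $H\to X$ given by $f\mapsto f(0)$ is
smooth; write $H_x$ for its fiber over $x$. The image of a general
$f\in H$ avoids any given closed subset of codimension at least 2 in
$X$.

For a general point $x$, let $K$ be a component of the normalized space
of rational curves of degree $d$ through $x$. It is a smooth projective
variety of dimension $e$, with a universal $\P^1$-bundle
$\pi\colon\mathcal{U}\to K$ and a map $\ev\colon\mathcal{U}\to X$.
Taking tangent directions at $x$ gives a finite morphism
$K\to\P(T_x)$, hence an ample line bundle $O_K(1)$, with class $\xi$.
Araujo and Castravet computed the Chern character of $K$
\cite[Proposition 1.3]{AC}. Define the Bernoulli numbers by
$z/(1-\exp(-z))=\sum_j B_jz^j/j!$.

\begin{theorem}
\label{ac}
For every $k\geq 1$,
$$\ch_k(T_K)=\sum_{j=0}^k\frac{B_j}{j!}\,\xi^j\,
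\pi_*\ev^*\ch_{k+1-j}(T)-\frac{\xi^k}{k!}.$$
\end{theorem}

The next lemma will exclude a boundary case in section \ref{numbers}.

\begin{lemma}
\label{boundary}
Let $X$ be a Fano variety of Picard number 1, dimension $n\geq 2$, and
even index. Then $\ch_k(T)$ is nonzero in rational cohomology for some
$k\geq 2$.
\end{lemma}

\begin{proof}
Suppose not. Then $\td(T)=\exp(\iota h/2)$. Kodaira vanishing gives
$\chi(X,O(-1))=0$, which says that $(\iota/2-1)^n=0$. So $\iota=2$,
$\ch(T)=n+2h$, and $e=2d-2$.

First suppose that $d=1$. Let $M$ be the component of the normalized
space of rational curves on $X$ which contains the curves in $H$. It
has dimension $n-1$, and it is projective because curves of degree 1
cannot break. Let $\Gamma\to M$ be a map from a smooth connected
projective curve whose image contains a curve from $H$. We get a ruled
surface $\pi\colon Y\to\Gamma$ with a map $\ev\colon Y\to X$. The map
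$T_\pi\to\ev^*T$ is injective as a map of sheaves on every fiber of
$\pi$, and so its cokernel $N$ is flat over $\Gamma$. Put
$N(-1)=N\otimes\ev^*O(-1)$. On a general fiber, $N(-1)$ is
$O(-1)^{n-1}$. So $\pi_*N(-1)=0$, and $R^1\pi_*N(-1)$ is a torsion
sheaf, supported exactly at the curves that are not free. Its length is
$-\chi(Y,N(-1))$.

The class $\eta=\ev^*h-c_1(T_\pi)/2$ is a multiple of the class of a
fiber, and $c_1(T_\pi)^2=0$. Therefore
$$\chi(Y,N(-1))=\int_Y(n-1+2\eta)(1-\eta)\,\pi^*\td(T_\Gamma)=0.$$
Since $\Gamma$ can pass through any point of $M$, all curves in $M$ are
free. The universal $\P^1$-bundle over $M$ is then \'etale over $X$,
and hence isomorphic to $X$. That is impossible, as $X$ has Picard
number 1 and $M$ has positive dimension.

Now suppose that $d\geq 2$. Theorem \ref{ac} gives
$\ch_k(T_K)=(2dB_k-1)\xi^k/k!$ for $k\geq 1$. In particular,
$c_1(T_K)=(d-1)\xi$, and so $K$ is Fano. By Riemann--Roch,
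$\chi(K,O_K(t))=C(t)\int_K\xi^{e}$, where $C(t)$ is the coefficient of
$z^{2d-2}$ in
\begin{equation}
\label{series}
\exp\bigg(\Big(t+\frac{d-1}{2}\Big)z+\sum_{k=2,4,6,\ldots}\beta_kz^k\bigg),
\qquad \beta_k=-\frac{B_k(2dB_k-1)}{k\cdot k!}.
\end{equation}
For $d=2$, this gives $1=\chi(K,O)=\frac{5}{36}\int_K\xi^2$, a
contradiction.

For $d\geq 3$, Bertrand's postulate gives a prime $\ell$ with
$d+2\leq\ell\leq 2d-1$. Consider even numbers $k\leq 2d-2$. By the von
Staudt--Clausen theorem, the $\ell$-adic valuation of $\beta_k$ is at
least 0 for $k<\ell-1$, exactly $-2$ for $k=\ell-1$, and at least $-1$
for $k>\ell$. Expand \eqref{series} as a product of exponentials. Up to
degree $2d-2$, the only other factors that need not be
$\ell$-integral are the terms $(t+(d-1)/2)^jz^j/j!$ with $j\geq\ell$,
whose coefficients have valuation at least $-1$. Each of these
non-integral factors has degree at least $\ell-1$ in $z$. Since
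$2(\ell-1)>2d-2$, no term of $C(t)$ involves two of them. It follows
that
$$\ell^2C(t)\equiv \ell^2\beta_{\ell-1}\,C'(t)\pmod{\ell},$$
where $C'(t)$ denotes the coefficient of $z^{2d-1-\ell}$ in
\eqref{series}. The right side is a nonzero polynomial modulo $\ell$,
of degree $2d-1-\ell\leq d-3$. But Kodaira vanishing on $K$ shows that
$C(t)$ has the $d-2$ roots $-1,\ldots,-(d-2)$, which are distinct
modulo $\ell$. This contradiction finishes the proof.
\end{proof}

\section{The Fock space of central charge one}

Let $\Lambda=\C[p_1,p_2,\ldots]$, graded with $p_i$ in degree $i$. For
$k\geq 1$, let $D_k$ be the derivation of $\Lambda$ with
$D_kp_i=ip_{i+k}$. We need the following form of a theorem of Kac and
Segal \cite[Lectures 6 and 8]{KR}, \cite{Segal}.

\begin{theorem}
\label{fock}
Let $c$ be an integer, and define operators on $\Lambda$ by
$$L_{-k}=D_k-cp_k+\sum_{i=1}^{k-1}p_ip_{k-i}\qquad(k\geq 1).$$
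For $n\geq 1$, the quotient $\Lambda_n/\sum_kL_{-k}\Lambda_{n-k}$ has
dimension 1 if $n=a'b'$ for some positive integers $a',b'$ with
$a'-b'=c$. Otherwise it is zero.
\end{theorem}

To compare with the usual statement, let the oscillators of modes $-k$
and $k$ act on $\Lambda$ as $\sqrt{2}\,p_k$ and
$(k/\sqrt{2})\,\partial/\partial p_k$, and let the zero mode act as
$-c/\sqrt{2}$. The $L_{-k}$ are then the negative modes of the
associated representation of the Virasoro algebra, which has central
charge 1. The theorem in the references says that this representation
is the direct sum of the irreducible highest weight modules of weights
$(|c|+2i)^2/4$ for $i\geq 0$, each occurring once. The generator of the
$i$th summand lies in degree $i(i+|c|)$, and these generators form a
basis for $\Lambda/\sum_kL_{-k}\Lambda$.

\section{An associative product on the tangent bundle}
\label{product}

From now on, $X$ is a Fano variety of Picard number 1 and dimension
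$n\geq 2$, and $s$ is a section of a rank-$n$ bundle $E$ on $X\times X$
whose zero scheme is the diagonal $\Delta$. Let $h_1$ and $h_2$ be the
two pullbacks of $h$ to $X\times X$. By the K\"unneth formula, there
are integers $a,b,m$ such that
\begin{align*}
c_1(E)&=ah_1+bh_2,\\
\ch_2(E)&=mh_1h_2+(\text{classes pulled back from the two factors}).
\end{align*}
The derivative of $s$ in the first variable identifies $E|_\Delta$ with
$T$, and so $X$ has index $a+b$. For the Grassmannian $\Gr(b,a+b)$ of
$b$-planes in $\C^{a+b}$, the bundle $S^*\boxtimes Q$ has these values
of $a$ and $b$, and $m=1$.

We recall the formalism of the Atiyah class
\cite{KapranovRW, Markarian}. For a smooth projective variety $Y$, put
$A_Y=T_Y[-1]$. Every object $F$ of the bounded derived category of $Y$
has an Atiyah class $\alpha_F\colon A_Y\otimes F\to F$. It is natural
in $F$, satisfies the Leibniz rule for tensor products, and is
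compatible with pullback. The derived category is a $\C$-linear
symmetric monoidal category with duals. We write morphisms in it using
variables $u,v,w$, as if $A_Y$ were a vector space. Permuting variables
means applying the symmetry of the tensor product, repeating a variable
means symmetrizing, and $\tr$ is the categorical trace. This notation
absorbs all signs.

Since $\Sym^kA_Y=(\bigwedge^kT_Y)[-k]$, the polynomial functions of
degree $k$ on $A_Y$ form the space
$$\Hom(\Sym^kA_Y,O)=H^k(Y,\Omega^k).$$
With the usual normalization, this identifies the ring of polynomial
functions with $\bigoplus_kH^{k,k}(Y)$, and $\ch(F)$ with the function
$\tr\exp(\alpha_F(u))$. Write $A=A_X$. In particular, $h$ is a linear
function on $A$.

\begin{lemma}
\label{associative}
There is an associative product $A\otimes A\to A$ whose left and right
multiplications $\lambda_u$ and $\rho_u$ satisfy
$\alpha_A(u)=\lambda_u-\rho_u$ and
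$$\tr(\lambda_u)=-a\,h(u),\qquad \tr(\rho_u)=b\,h(u),\qquad
\tr(\lambda_u\rho_v)=m\,h(u)h(v).$$
\end{lemma}

\begin{proof}
We have $A_{X\times X}=A_1\oplus A_2$, where $A_i=\pr_i^*A$. So the
Atiyah class of an object $F$ on $X\times X$ has two components,
$\alpha^1_F$ and $\alpha^2_F$. They commute. Indeed, $\alpha^1$
vanishes on $A_2$, which is pulled back from the second factor, and so
naturality of $\alpha^1$ for the morphism
$\alpha^2_F\colon A_2\otimes F\to F$ says that
$\alpha_F^1(u)\alpha_F^2(w)=\alpha_F^2(w)\alpha_F^1(u)$. Take $F=E[-1]$
and restrict to $\Delta$. We get two morphisms
$\mu_1,\mu_2\colon A\otimes A\to A$ with sum $\alpha_A$, such that
\begin{equation}
\label{commute}
\mu_1(u,\mu_2(w,v))=\mu_2(w,\mu_1(u,v)).
\end{equation}

The section $s$ relates $\mu_1$ to $\mu_2$. Cover $X$ by small analytic
charts $z_i\colon U_i\to\C^n$. The components of $s$ generate the ideal
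of $\Delta$, and so do the components of $z_i(x)-z_i(y)$. So there are
local frames for $E$ near $\Delta$ in which $s(x,y)=z_i(x)-z_i(y)$.
Their transition matrices satisfy
$$z_i(x)-z_i(y)=g_{ij}(x,y)\,\big(z_j(x)-z_j(y)\big).$$
Work in the coordinates $z_j$. Differentiate this equation in $x$ along
a constant vector $\zeta$ and in $y$ along a constant vector $\zeta'$,
and then set $x=y$. The result is
$$(\partial^{x}_{\zeta}g_{ij})\,\zeta'=(\partial^{y}_{\zeta'}g_{ij})\,\zeta
\quad\text{on }\Delta.$$
The two components of the Atiyah class of $E$ are represented, up to a
common constant, by the cocycles $g_{ij}^{-1}\partial^xg_{ij}$ and
$g_{ij}^{-1}\partial^yg_{ij}$. Thus their restrictions to $\Delta$, as
elements of $\Ext^1(T\otimes T,T)$, differ by switching the two factors
of $T\otimes T$. The symmetry of $A\otimes A=(T\otimes T)[-2]$ is minus
that of $T\otimes T$. Therefore $\mu_2(w,v)=-\mu_1(v,w)$.

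Define $uv=\mu_1(u,v)$. Then $\mu_2(w,v)=-vw$, and \eqref{commute}
becomes $u(vw)=(uv)w$. Finally, the formulas for $c_1(E)$ and
$\ch_2(E)$ say that for $F=E[-1]$,
$$\tr\alpha^1_F(u)=-a\,h(u),\quad \tr\alpha^2_F(v)=-b\,h(v),\quad
\tr\big(\alpha^1_F(u)\alpha^2_F(v)\big)=-m\,h(u)h(v).$$
These are equalities of morphisms from $A_1$, $A_2$, and
$A_1\otimes A_2$ to $O$. Restricting them to $\Delta$ gives the three
trace formulas.
\end{proof}

For $i\geq 1$, let $p_i\in H^{i,i}(X)$ be the function
$u\mapsto h(u^i)$. Thus $p_1=h$, and every element of $\Lambda$ gives a
cohomology class on $X$. Associativity gives
$\lambda_u^i=\lambda_{u^i}$ and $\rho_u^j=\rho_{u^j}$. So, for
$i,j\geq 1$,
\begin{equation}
\label{traces}
\tr(\lambda_u^i)=-ap_i,\qquad \tr(\rho_u^j)=bp_j,\qquad
\tr(\lambda_u^i\rho_u^j)=mp_ip_j.
\end{equation}
Since $\lambda_u$ and $\rho_u$ commute, we can expand
$\ch(T)=-\tr\exp(\lambda_u-\rho_u)$ to get
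\begin{equation}
\label{chT}
\ch(T)=n+a\sigma_++b\sigma_-+m\sigma_+\sigma_-,\qquad
\sigma_\pm=\sum_{i\geq 1}(\pm 1)^{i-1}\frac{p_i}{i!}.
\end{equation}

The classes $p_i$ are rational. To see this, note that the component of
$\ch_i(E)$ in $H^i(X\times X,\pr_1^*\Omega^i)$ is pulled back from the
first factor, because $O_X$ has no higher cohomology. So its
restrictions to $\Delta$ and to $X\times y$ agree, which gives
$\ch_i(E|_{X\times y})=ap_i/i!$. In the same way,
$\ch_i(E|_{x\times X})=(-1)^{i-1}bp_i/i!$. At least one of $a$ and $b$
is nonzero.

\begin{theorem}
\label{virasoro}
For $1\leq k\leq n$ and $f\in\Lambda_{n-k}$,
$$\int_X\bigg(D_kf-(a-b)p_kf+m\sum_{i=1}^{k-1}p_ip_{k-i}f\bigg)=0.$$
Also, $D_k$ is induced by a derivation of the ring
$\bigoplus_iH^{i,i}(X)$.
\end{theorem}

\begin{proof}
A morphism $\theta\colon\Sym^{k+1}A\to A$ can be viewed as a polynomial
vector field on $A$. It acts on polynomial functions as a derivation.
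It also has a divergence $\dv(\theta)\in H^{k,k}(X)$, the trace of its
derivative. The usual formula
$$\dv(f\theta)=\theta(f)+f\dv(\theta)$$
holds, because the derivative of $f\theta$ is
$df\otimes\theta+f\,d\theta$, and the trace of the first term is
$\theta(f)$. If $f$ has degree $n-k$, then $f\theta=0$, since
$\Sym^{n+1}A=0$. In that case $\theta(f)+f\dv(\theta)=0$.

Take $\theta(u)=u^{k+1}$. By associativity, $\theta(p_i)=ip_{i+k}$, and
so $\theta$ induces $D_k$. The derivative of $\theta$ at $u$ is
$\sum_{i=0}^k\lambda_u^i\rho_u^{k-i}$. By \eqref{traces}, its trace is
$(b-a)p_k+m\sum_{i=1}^{k-1}p_ip_{k-i}$.
\end{proof}

\section{Chern numbers}
\label{numbers}

\begin{lemma}
\label{positive}
The integer $m$ is positive.
\end{lemma}

\begin{proof}
For $\gamma\in H^{j,j}(X)$ with $j\leq n$, put
$\langle\gamma\rangle=\int_X\gamma h^{n-j}/\int_Xh^n$. Let $c=a-b$ and
$t=\langle p_2\rangle$. Apply Theorem \ref{virasoro} with $(k,f)$ equal
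to $(1,p_1^{n-1})$, $(2,p_1^{n-2})$, and $(1,p_2p_1^{n-3})$. We get
\begin{align*}
(n-1)t&=c,\\
(n-2)\langle p_3\rangle+m&=ct,\\
2\langle p_3\rangle+(n-3)\langle p_2^2\rangle&=ct.
\end{align*}
Here terms with coefficient zero are omitted, as is the last equation
when $n=2$. Let $\gamma=p_2-th^2$, so that $\langle\gamma\rangle=0$. If
$n\leq 3$, then $H^{2,2}(X)$ has dimension 1; so $\gamma=0$, and the
equations give $m=t^2$. If $n\geq 4$, they give
$$m=t^2+\binom{n-2}{2}\langle\gamma^2\rangle.$$
In this case $\gamma$ is a rational $(2,2)$-class, and it is primitive
because $H^{2n-2}(X,\C)$ has dimension 1. By the Hodge--Riemann
relations, $\langle\gamma^2\rangle>0$ unless $\gamma=0$.

So $m\geq 0$ in all cases. If $m=0$, then $a=b$ and $p_2=0$. Applying
the derivation $D_1$ repeatedly shows that $p_i=0$ in cohomology for
all $i\geq 2$. Then \eqref{chT} gives $\ch(T)=n+2ah$, contradicting
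Lemma \ref{boundary}.
\end{proof}

\begin{lemma}
\label{lower}
Suppose that $m=1$ and that $a$ and $b$ are positive. Then $ab\leq n$.
\end{lemma}

\begin{proof}
Integration over $X$ is a nonzero linear form on $\Lambda_n$. By
Theorem \ref{virasoro}, it vanishes on the images of the operators
$L_{-k}$ with $c=a-b$. Theorem \ref{fock} therefore gives positive
integers $a',b'$ with $n=a'b'$ and $a'-b'=a-b$. Let $G=\Gr(b',a'+b')$.
The results of section \ref{product} apply to $G$ as well, and so
integration over $G$ vanishes on the same subspace. By Theorem
\ref{fock} again, $\int_Xf=\kappa\int_Gf$ for all $f\in\Lambda_n$, with
a constant $\kappa\neq 0$.

The Todd class is $\exp(c_1/2)$ times a universal series in the classes
$\ch_{2i}$. By \eqref{chT}, the classes $\ch_{2i}(T)$ are given by the
same elements of $\Lambda$ for $X$ and for $G$. Put $r=a-a'=b-b'$. The
indices of $X$ and $G$ differ by $2r$, and so Riemann--Roch gives
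$$\chi(X,O(-1))=\kappa\,\chi(G,O(r-1)).$$
The left side is zero by Kodaira vanishing, as $a+b\geq 2$. The right
side is nonzero if $r\geq 1$. So $r\leq 0$, and $ab\leq a'b'=n$.
\end{proof}

\section{Restriction to pairs of lines}

We return to the family $H$ of maps of degree $d$ from section
\ref{curves}.

\begin{lemma}
\label{splitting}
We have $m=d=1$, and $a$ and $b$ are positive. For every $f\in H$,
\begin{equation}
\label{split}
(f\times f)^*E\cong O(1,1)\oplus O(1,0)^{a-1}\oplus O(0,1)^{b-1}
\oplus O^{n-a-b+1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $F=(f\times f)^*E$. Its restriction to the diagonal of
$\P^1\times\P^1$ is $f^*T$. Filtering sections by their order of
vanishing along the diagonal, we have
$$h^0(F(i,j))\leq\sum_{r\geq 0}h^0(\P^1,f^*T(i+j-2r)).$$
By \eqref{standard}, it follows that $h^0(F(-1,-1))\leq 1$ and that
$h^0(F(i,j))=0$ for $i+j\leq -3$. The same argument for $F^*$, with
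Serre duality, shows that $h^2(F(i,j))=0$ for $i+j\geq -3$. By
Riemann--Roch,
$$md^2=\chi(F(-1,-1))=h^0(F(-1,-1))-h^1(F(-1,-1))\leq 1.$$
Since $m$ is a positive integer, $m=d=1$. Moreover,
$h^0(F(-1,-1))=1$ and $h^1(F(-1,-1))=0$. In the exact sequence
$$0\to F(-2,-2)\to F(-1,-1)\to f^*T(-2)\to 0,$$
the last map is therefore an isomorphism on $H^0$, and so
$h^1(F(-2,-2))=0$.

Thus $F(-1,-1)$ has cohomology only in degree 0, $F(-2,-1)$ and
$F(-1,-2)$ only in degree 1, and $F(-2,-2)$ only in degree 2.
Beilinson's resolution of the diagonal \cite{Beilinson}, applied to
both factors of $\P^1\times\P^1$, gives a spectral sequence converging
to $F$ with
\begin{align*}
E_1^{0,q}&=H^q(F(-1,-1))\otimes O(1,1),\\
E_1^{-1,q}&=\big[H^q(F(-2,-1))\otimes O(0,1)\big]\oplus
\big[H^q(F(-1,-2))\otimes O(1,0)\big],\\
E_1^{-2,q}&=H^q(F(-2,-2))\otimes O.
\end{align*}
All nonzero terms have total degree 0. So $F$ is an iterated extension
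of these four line bundles, with $O(1,1)$ occurring once. The groups
$\Ext^1$ between them vanish, and so $F$ is a direct sum. The rank and
first Chern class determine the other multiplicities, which are of
course nonnegative.
\end{proof}

The bundle \eqref{split} has no infinitesimal deformations. So the
pairs $(f,g)\in H\times H$ for which $(f\times g)^*E$ is isomorphic to
it form an open set $U_0$ containing the diagonal. Take $(f,g)\in U_0$,
and put $x=f(0)$ and $y=g(0)$. The subbundles
$O(1,1)\oplus O(1,0)^{a-1}$ and $O(1,1)\oplus O(0,1)^{b-1}$ are
canonical. Their fibers at $(0,0)$ are subspaces
$$P(f,y)\subset E_{x,y}\quad\text{and}\quad P'(x,g)\subset E_{x,y}$$
of dimensions $a$ and $b$. As the notation indicates, the first depends
only on $f$ and $y$: it is the fiber at 0 of the positive part of
$(f\times y)^*E\cong O(1)^a\oplus O^{n-a}$. Likewise, the second
depends only on $x$ and $g$. They meet in a line $\varphi(f,g)$, the
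fiber of $O(1,1)$.

\begin{lemma}
\label{submersion}
There is an open set $U\subset U_0$ containing the diagonal such that,
for each $(f,g)\in U$, the maps
$$\varphi(f,\cdot)\colon H_y\dashrightarrow\P(P(f,y))\quad\text{and}\quad
\varphi(\cdot,g)\colon H_x\dashrightarrow\P(P'(x,g))$$
are submersions at $g$ and at $f$, respectively.
\end{lemma}

\begin{proof}
The condition is open, and so it is enough to check it at a point
$(f,f)$. The line $\varphi(f,f)\subset T_x$ is the fiber of
$O(2)\subset f^*T$, which is the tangent direction of $f$ at 0. Tangent
vectors to $H_x$ are sections of $f^*T$ that vanish at 0, and their
derivatives at 0 fill the fiber of $O(2)\oplus O(1)^e$. So the map
$H_x\to\P(T_x)$ given by $f\mapsto\varphi(f,f)$ has rank
$e=(a-1)+(b-1)$. Its derivative is the sum of the derivatives of
$\varphi(f,\cdot)$ and $\varphi(\cdot,f)$, whose ranks are at most
$a-1$ and $b-1$. Both bounds must be attained.
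\end{proof}

Write $E^x$ for the bundle $E|_{x\times X}$. For $f\in H_x$, define a
sheaf on $X$ by
$$P_f=(\pr_X)_*\big((f\times\id)^*E\otimes O_{\P^1}(-1)\big).$$
It is reflexive, being locally the kernel of a map of vector bundles,
and its isomorphism class does not change when $f$ is reparametrized.
Let $V_f$ be the open set of points $y$ with
$(f\times y)^*E\cong O(1)^a\oplus O^{n-a}$. Restriction to $0\times X$
embeds $P_f$ in $E^x$, and over $V_f$ it is the subbundle with fibers
$P(f,y)$. If $(f,g)\in U$, then $g$ maps into $V_f$, and
$$g^*P_f\cong O(1)\oplus O^{a-1},$$
where $O(1)$ has fiber $\varphi(f,g)$ at 0. So $P_f$ has rank $a$ and
degree 1. Note that for each $f$, we have $(f,g)\in U$ for all $g$ in a
dense open subset of $H$.

\begin{lemma}
\label{stable}
Every nonzero torsion-free quotient of $P_f$ has positive degree. In
particular, $P_f$ is slope-stable.
\end{lemma}

\begin{proof}
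Let $G$ be a torsion-free quotient of degree at most 0. For $g$ in a
dense open subset of $H$, the sheaf $G$ is locally free along $g$, and
$g^*G$ is a quotient of $O(1)\oplus O^{a-1}$. So $g^*G$ is trivial, and
$\varphi(f,g)$ maps to zero in the fiber of $G$ at $y=g(0)$. As $g$
varies in $H_y$, these lines span $P(f,y)$, by Lemma \ref{submersion}.
Hence $G=0$. It follows that every subsheaf of $P_f$ of smaller rank
has degree at most 0.
\end{proof}

\begin{lemma}
\label{sum}
For general $x\in X$, there is a slope-stable vector bundle $Q^x$ of
rank $a$ and degree 1 such that $E^x\cong(Q^x)^{\oplus b}$. Moreover,
$P_f\cong Q^x$ for every $f\in H_x$.
\end{lemma}

\begin{proof}
Take $f\in H_x$. By Lemma \ref{submersion}, there are
$f_1,\ldots,f_b\in H_x$ such that $(f_i,g)\in U$ and the lines
$\varphi(f_i,g)$ span $P'(x,g)$, for $g=f$ and hence for general $g$.
Consider the map
$$\Psi\colon P_{f_1}\oplus\cdots\oplus P_{f_b}\to E^x,$$
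and let $G^x$ be its cokernel modulo torsion. We will show that $G^x=0$
for general $x$.

For general $g$, the pullback of $\Psi$ is a map
$O(1)^b\oplus O^{b(a-1)}\to O(1)^b\oplus O^{n-b}$ which is an
isomorphism on the positive parts. Its cokernel is a trivial bundle.
So $g^*G^x$ is trivial. Therefore $G^x$ has degree 0, and all its
subsheaves have degree at most 0. By Lemma \ref{stable}, $P_{f'}$ maps
to zero in $G^x$ for every $f'\in H_x$.

We now describe $G^x$ in a way that is symmetric in the two factors.
Let $W_{x,y}\subset E_{x,y}$ be the span of the lines $\varphi(f',g)$
for all $(f',g)\in U$ lying over $(x,y)$. These spaces form a subbundle
of $E$ on a dense open subset of $X\times X$. Indeed, the $n$-fold
fiber product of $U$ over $X\times X$ is smooth over $X\times X$. On
the open subset where the span of the $n$ lines has the largest
dimension, that span equals $W_{x,y}$, and so it descends. Extend this
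subbundle to a saturated subsheaf $W\subset E$, and put $G=E/W$.

By Lemma \ref{submersion}, $W_{x,y}$ is also the span of the subspaces
$P(f',y)$ for the same pairs $(f',g)$. For general $x$, and then
general $y$, it therefore contains the image of $\Psi$ and maps to zero
in $G^x$. So, for general $x$, the quotients $G|_{x\times X}$ and $G^x$
of $E^x$ agree generically. Both are locally free outside codimension
2, and hence $G|_{x\times X}$ has degree 0. Exchanging the two factors
shows that $G|_{X\times y}$ also has degree 0, for general $y$. Thus
$\det G$ is trivial.

Suppose that $G$ has rank $r>0$. Then there is a nonzero map
$\bigwedge^rE\to O$. Since $X$ is rationally connected, there is a map
$\gamma\colon\P^1\to X$ with $\gamma^*T$ ample. The curve
$(\gamma,\gamma)$ in $X\times X$ is free, and $E$ is ample on it. Its
small deformations cover a Zariski-dense subset of $X\times X$, and $E$
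is ample on them too. Every map $\bigwedge^rE\to O$ vanishes on all
these curves, a contradiction. So $G=0$.

Thus $\Psi$ is generically surjective for general $x$. By Lemmas
\ref{lower} and \ref{splitting}, the rank $ab$ of its source is at most
$n$. So $\Psi$ is generically an isomorphism, between reflexive sheaves
which both have degree $b$. Its determinant is a nonzero constant, and
so $\Psi$ is an isomorphism. In particular, each $P_{f_i}$ is a vector
bundle.

By Lemma \ref{submersion}, we can choose $f_0\in H_x$ such that
$\varphi(f_0,f)$ has a nonzero component in each of the lines
$\varphi(f_i,f)$. Then every projection $P_{f_0}\to P_{f_i}$ is
nonzero. A nonzero map between stable reflexive sheaves of the same
rank and degree is an isomorphism. So the $P_{f_i}$ are all isomorphic
to one bundle $Q^x$. For any $f'\in H_x$, the inclusion
$P_{f'}\subset E^x$ gives a nonzero map $P_{f'}\to Q^x$, which is again
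an isomorphism.
\end{proof}

\section{Characterization of Grassmannians}

\begin{theorem}
\label{main}
Let $X$ be a smooth complex Fano variety of Picard number 1. Let $E$ be
a vector bundle of rank $\dim X$ on $X\times X$, with a section $s$
whose zero scheme is the diagonal. Then there is an isomorphism from
$X$ to a Grassmannian under which $(E,s)$ becomes $S^*\boxtimes Q$ with
its tautological section.
\end{theorem}

Lemma \ref{sum} implies that the tangent directions of the curves in
$H$ through a general point are dense in a Segre variety. One could
then identify $X$ by Mok's recognition theorem \cite{Mok}. We argue
directly, which identifies $E$ and $s$ as well.

\begin{proof}
In dimension 1, we have $X=\P^1$ and $E=O(\Delta)$, and the theorem is
clear. Assume that $n\geq 2$, and let $V\subset X$ be a dense open set,
contained in the image of $H\to X$, on which Lemma \ref{sum} holds.

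We first show that $Q^x$ is independent of $x\in V$. If two points of
$V$ lie on a curve $f\in H$, then their bundles are both isomorphic to
$P_f$. The family $E^x$ defines a morphism from $V$ to the projective
moduli space of semistable sheaves on $X$ \cite[Theorem 4.3.4]{HL}, and
the image of $x$ determines $Q^x$. This rational map on $X$ is given by
a linear system whose base locus has codimension at least 2. A general
curve in $H$ avoids the base locus and is contracted. So the linear
system has degree 0, and the map is constant. Write $Q$ for the common
bundle $Q^x$. Since $Q$ is stable, $\End(Q)=\C$.

Next, let $f\in H$ be a curve that meets $V$, so that $P_f\cong Q$. The
open set $V_f$ contains a complete curve. Since $X$ has Picard number
1, its complement has codimension at least 2. On $\P^1\times V_f$,
there is an exact sequence
$$0\to O(1)\boxtimes Q\to(f\times\id)^*E\to O\boxtimes N\to 0$$
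for some vector bundle $N$ on $V_f$. For $t\in\P^1$ with $f(t)\in V$,
the first map restricts on $t\times V_f$ to a nonzero map
$Q\to Q^{\oplus b}$, which is split. So $N\cong Q^{\oplus(b-1)}$, and
the class of the extension in $H^0(\P^1,O(1))\otimes\Ext^1_{V_f}(N,Q)$
vanishes at almost all $t$. Hence the class is zero. It follows that
$E^{f(t)}\cong Q^{\oplus b}$ for every $t$, first on $V_f$ and then on
$X$.

The curves in $H$ that meet $V$ cover an open set $V'$, whose
complement again has codimension at least 2. We have shown that
$E^x\cong Q^{\oplus b}$ for all $x\in V'$. By cohomology and base
change, the reflexive sheaf $B=(\pr_1)_*(E\otimes\pr_2^*Q^*)$ is a
bundle of rank $b$ on $V'$, and $B\boxtimes Q\to E$ is an isomorphism
over $V'\times X$. Restricting to $V'\times y$ and extending across
codimension 2 gives $B^{\oplus a}\cong E|_{X\times y}$. So $B$ is a
vector bundle of degree 1 on $X$. Putting $S=B^*$, we have
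$$E\cong S^*\boxtimes Q$$
on all of $X\times X$.

It remains to use the section, which is now a tensor in
$H^0(X,S^*)\otimes H^0(X,Q)$. Write it as a sum of $r$ decomposable
tensors, with $r$ minimal. This gives maps $i\colon S\to O^r$ and
$q\colon O^r\to Q$ with $s(x,y)=q_y\circ i_x$, such that the images of
the maps $i_x$ span $\C^r$. In local frames, the two partial
derivatives of $s$ at $(x,x)$ send a tangent vector $\zeta$ to
$q_x\circ\partial_\zeta i$ and to $(\partial_\zeta q)\circ i_x$. Both
are isomorphisms $T_x\to\Hom(S_x,Q_x)$. So $q_x$ is surjective and
$i_x$ is injective. Since $q\circ i=0$, we get an exact sequence of
vector bundles
\begin{equation}
\label{last}
0\to M\to O^r/S\to Q\to 0,
\end{equation}
where $M$ has degree 0.

The derivative of the subbundle $S\subset O^r$ is a map
$T\to S^*\otimes(O^r/S)$ whose composite to $S^*\otimes Q$ is an
isomorphism. So \eqref{last} splits after tensoring with $S^*$. Because
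$O$ is a direct summand of $S\otimes S^*$, the sequence \eqref{last}
itself splits. Thus $M$ is a globally generated bundle of degree 0,
and hence trivial. The resulting surjection $O^r\to M$ is a constant
matrix which kills every $S_x$. These subspaces span $\C^r$, and so
$M=0$ and $r=a+b$.

The morphism $X\to\Gr(b,a+b)$ defined by $S\subset O^{a+b}$ therefore
has bijective derivative everywhere. It is injective, since $S_x=S_y$
implies that $s(x,y)=0$. So it is an isomorphism, and by construction
$S$, $Q$, and $s$ are the tautological bundles and section.
\end{proof}

\begin{corollary}
\label{picard}
Let $X$ be a smooth complex projective variety whose Picard group is
generated by an effective ample divisor. Then $X$ has the diagonal
property if and only if it is a Grassmannian. In particular, a smooth
complete intersection of dimension $n\geq 3$ in projective space has
the diagonal property if and only if it is isomorphic to $\P^n$ or to
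the quadric fourfold.
\end{corollary}

\begin{proof}
If such a variety has the diagonal property, then it is Fano
\cite[Theorem 2]{PSP}, and Theorem \ref{main} applies. By the Lefschetz
hyperplane theorem, a complete intersection of dimension $n\geq 3$ has
Picard group generated by a hyperplane section, and its fourth Betti
number is 1 unless $n=4$. A Grassmannian other than a projective space
has fourth Betti number 2. The only such Grassmannian of dimension 4 is
$\Gr(2,4)$, the quadric fourfold.
\end{proof}

\end{document}
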